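\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pd}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\lam}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ai}{\alpha}
\newcommand{\e}{\epsilon}
\newcommand{\J}{\mathcal{J}}
\newcommand{\no}[1]{\left\lVert#1\right\rVert}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[Singular points modeled on quadratic cylinders]{In an analytic metric every singular point modeled on a quadratic cylinder is isolated or lies on an analytic arc}
\author{Claude}
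\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose a minimal hypersurface in a real analytic Riemannian manifold has the unique tangent cone $C\times\R$ at a point, with multiplicity one, where $C$ is the Simons cone or any other area-minimizing quadratic cone. We prove that near this point the singular set is either the point alone or a real analytic arc. We assume no symmetry and no absence of gaps. Thus the Cantor sets of such singularities that exist in smooth metrics cannot occur in Euclidean space. For these singularities, this answers the Euclidean form of a question of Almgren.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Which sets can be the singular set of an area-minimizing surface? Almgren asked in particular whether the singular set can be of Cantor type, possibly of non-integer dimension (Problem 5.4 in \cite{GMT}).

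If one is free to choose a smooth ambient metric, there is a great deal of flexibility. Liu realized every finite graph as the singular set of a calibrated $3$-dimensional surface (\cite{L1}), and then produced fractal singular sets (\cite{L2}). Simon constructed stable minimal hypersurfaces whose singular set is an arbitrary closed subset of a line or of a higher dimensional subspace (\cite{S3}; see \cite{L3} for the area-minimizing problem). The singularities in Simon's examples are modeled on cylinders over quadratic cones. Halavati and Spolaor constructed a minimal hypersurface in a smooth metric on $\R^9$ with isolated singular points converging to a point whose tangent cone is the Simons cone times a line (\cite{HaS}).

None of these metrics is real analytic, and the constructions do not say what happens in Euclidean space. There the singular set of a minimizing hypersurface is rectifiable (\cite{S1}\cite{NV}), and near suitable cylindrical tangent cones it is a $C^{1,\ai}$ submanifold provided it has no gaps (\cite{S1}). Both results allow Cantor sets, whose gaps occur at all scales. The closest earlier work is due to Sz\'ekelyhidi (\cite{Sz2}). He proved that a minimal hypersurface which approaches $C\times\R$ to infinite order coincides with it. He deduced, for quadratic cones outside the lowest dimension, that a hypersurface with tangent cone $C\times\R$ \emph{which has all the rotational symmetries of $C$} either is the cylinder or has an isolated singularity.

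In this manuscript we determine the singular set near such points with no symmetry assumption. Admissible cones are defined in Definition \ref{adm}. They include all area-minimizing quadratic cones, i.e., cones over $S^k\times S^l$.

\begin{thm}\label{main}
Let $M$ be a stationary integral varifold of codimension one in a real analytic Riemannian manifold. Suppose that $C\times\R$, with multiplicity one, is the unique tangent cone of $M$ at a point $o$, and that $C$ is admissible. Then in a neighborhood of $o$ the singular set of $M$ is either $\{o\}$ or a real analytic arc through $o$. In the second case the tangent cone at every point of the arc is a rotation of $C\times\R$.
\end{thm}

By an area-minimizing hypersurface we mean the boundary of a set of locally least perimeter.

\begin{cor}\label{euc}
Let $M$ be an area-minimizing hypersurface in an open subset of Euclidean space.
\begin{enumerate}
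\item If some tangent cone at $o$ is $C\times\R$ with $C$ quadratic, then near $o$ the singular set is $\{o\}$ or a real analytic arc.
\item Suppose the ambient dimension is $9$, and that $C$ is quadratic whenever $C\times\R$ is a singular tangent cone of $M$. Then the singular set is a countable union of points and real analytic arcs. In particular, if it is nonempty, its Hausdorff dimension is $0$ or $1$, and it is not a Cantor set.
\end{enumerate}
\end{cor}

\begin{rem}
Nine is the first ambient dimension in which a minimizing hypersurface can have non-isolated singularities. The cones over $S^3\times S^3$ and $S^2\times S^4$ are the only known singular minimizing hypercones in $\R^8$.
\end{rem}
\begin{rem}
Theorem \ref{main} fails for smooth metrics by \cite{S3} and \cite{HaS}. Both alternatives occur in Euclidean space. Isolated singularities are constructed in \cite{Sz2}, and the cylinder itself has a singular line. For non-product minimal submanifolds with non-isolated cylindrical singularities, see Mazzeo and Parker (\cite{MP}).
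\end{rem}
\begin{rem}
We do not settle Almgren's question in full. We do not treat cylinders $C\times\R^k$ with $k\ge2$, cones that are not admissible, or higher codimension, which is the setting of \cite{L1}.
\end{rem}

\subsection{Sketch of the proof}
Let $t$ be the coordinate along the axis of the cylinder. A gap in the singular set is a place where the cross section of $M$ is a small Hardt--Simon smoothing of $C$. From outside, the gap is seen as a term $a(t)r^\ga\varphi$ in the height of $M$, where $r^\ga\varphi$ is the positive Jacobi field of $C$. We call $a$ the gap function. We would like to say that $a$ is analytic, so that it vanishes identically or has isolated zeros. This cannot be expected to hold exactly, since the smoothings act back on $a$ through non-analytic terms. Moreover, without symmetry, $a$ must be measured against a curved singular surface that is not known in advance.

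We compare $M$ with \emph{models}. These are approximately minimal surfaces that are singular along a whole curve and depend holomorphically on $t$ in a lens shaped domain. Suppose a model fits $M$ with error $\de$. A barrier argument shows that the smoothings act back only at order $\de^p$, with $p>1$. Up to this order, $M$ is described by a solution of a linear equation. Deforming the $t$-interval into complex contours shows that this solution, and with it the gap function, is holomorphic on almost the whole lens.

Now shrink the lens until the gap function is smaller than $\de^q$, where $1<q<p$. One step of Newton's method then gives a model with error $\de^q$, whose gap function is almost unchanged. If this can be repeated forever on lenses of definite size, the models converge to $M$, and the singular set is an analytic arc. If not, the three circles theorem forces the amounts by which we shrink to grow geometrically. This is where we need the lenses to be almost round. We end up with a holomorphic function that describes the gaps of $M$ with an error much smaller than its own size. Comparing these functions at consecutive scales shows that they are asymptotic to a monomial. Hence the singular point is isolated.

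Several ingredients are borrowed. The use of the Hardt--Simon foliation \cite{HS} to control a hypersurface near the axis follows \cite{Sz1}\cite{Sz2}\cite{ES}. The linear theory on the cone is from \cite{CHS}. The contour deformation is the method of complex scaling (see \cite{SZ}), combined with Angenent's parameter trick (\cite{An}). Newton's method on shrinking complex domains goes back to Kolmogorov.

The sections are arranged as follows. After fixing notations, we prove the barrier estimate and study the linearized equation. Then we improve a model once, iterate the improvement, and prove the theorem. The appendices contain two lemmas on holomorphic functions and the calculation for quadratic cones.

\section{Notations and basic definitions}
\subsection{General set up}
Points of $\R^{n+2}$ are written $(z,t)\in\R^{n+1}\times\R$, and $r=|z|$. We fix a non-flat area-minimizing hypercone $C\subset\R^{n+1}$ with smooth link and unit normal $\nu$. For a small $\theta>0$, the points
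$$z=\cos(h/r)\,y+r\sin(h/r)\,\nu(y),\qquad y\in C,\quad |y|=r,\quad|h|<3\theta r,$$
fill a conical neighborhood of $C$, on which $(y,h)$ are coordinates. The graph of a function $f(y,t)$ with $|f|\le\theta r$ is $\{h=f\}$. We write
$$|f|_2=|f|+r|\na f|+r^2|\na^2f|,\qquad d_f=\min\{|h-f|,\theta r\},$$
with derivatives in $(y,t)$. We set $d_f=\theta r$ wherever $h$ or $f$ is undefined. The mean curvature of a graph is given the sign for which its linearization at $C\times\R$ is $L_C+\pd_t^2$, where $L_C=\Delta_C+|A_C|^2$.

We use $M$ for both a varifold and its support. The monotonicity formula, the compactness and constancy theorems, and Allard's theorem can be found in \cite{S0}. We need three further standard facts about stationary integral varifolds.
\begin{itemize}
\item[(M1)] If $M$ lies locally in $\{h\le f\}$ and touches the graph of a $C^2$ function $f$, then this graph has nonnegative mean curvature at the contact point (\cite{Wh}).
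\item[(M2)] If $M$ lies on one side of a connected smooth minimal hypersurface and touches it, then $M$ contains it (\cite{SW}). The same holds for $C\times\R$, since by \cite{Il} the contact set cannot lie in the axis.
\item[(M3)] Suppose that along a chain of overlapping balls, with bounded mass ratios, the support of $M$ is sufficiently close to a nearly flat hypersurface. If $M$ is a graph of multiplicity one in one ball, then it is so in all of the slightly smaller balls. Indeed, by compactness and constancy, $M$ is close in each ball to an integer multiple of the hypersurface. The integers agree on overlaps, and Allard's theorem applies.
\end{itemize}

We say that $(M,g)$ is \emph{$\e$-close} to the cylinder if the following holds. The metric $g$ extends holomorphically to the complex ball of radius $10$ and differs there from the Euclidean metric by at most $\e$. The varifold $M$ is $g$-stationary in $B_{10}$ and lies within $\e$ of the multiplicity one varifold $C\times\R$, in a fixed metric for varifold convergence. We assume this, with $\e$ small, until Section \ref{pf}.

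In that case $M$ is the graph of a function $u$ over $\{\frac12\le r\le2,\ |t|\le2\}$. By Morrey's estimates (\cite{Mo}) there is $R_0\in(0,1)$, independent of $\e$, such that for $\frac34\le r\le1$ the function $u$ extends holomorphically in $t$ to $|t|<2R_0$. The extension tends to zero with all derivatives as $\e\to0$.

\subsection{Admissible cones}
Let $\mu_1<\mu_2\le\cdots$ be the eigenvalues of $-\Delta-|A|^2$ on the link, with eigenfunctions $\varphi_j$, and let $\varphi=\varphi_1>0$. Put $m=-\frac{n-2}{2}$. The \emph{exponents} of $C$ are the numbers $\ga_j=m+\sqrt{m^2+\mu_j}$, so that $L_C(r^{\ga_j}\varphi_j)=0$. We write $\ga=\ga_1<0$.

By Hardt and Simon (\cite{HS}), each side of $C$ is foliated by the dilates of a smooth connected minimizing hypersurface.

\begin{defn}\label{adm}
The cone $C$ is admissible if the following conditions hold.
\begin{itemize}
\item It is strictly stable, i.e., $\ga>m$.
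\item It is strictly minimizing. By Theorem 3.2 in \cite{HS}, this means that the leaves can be labeled $S_a$, $a\in\R$, with $S_0=C$, so that near infinity $S_a$ is the graph of $(a+o(1))r^\ga\varphi$.
\item If $j\ge2$ and $\ga_j\le1$, then $r^{\ga_j}\varphi_j$ is the normal component of a translation ($\ga_j=0$) or of a rotation ($\ga_j=1$).
\end{itemize}
\end{defn}
From now on $C$ is admissible. Strict stability gives
\begin{equation}\label{hardy}
\int_C|\na w|^2-|A_C|^2|w|^2\ge c\int_C|\na w|^2+r^{-2}|w|^2
\end{equation}
for compactly supported $w$, and
\begin{equation}\label{super}
L_C(r^\mu\varphi)=-c_\mu r^{\mu-2}\varphi,\qquad c_\mu>0,\qquad\text{for }m\le\mu<\ga.
\end{equation}

\subsection{Choice of constants}\label{const}
Fix $\si\in(0,\frac12)$ so that no exponent lies in $(1,1+\si]$, and $\ga+\si$ is negative and not an integer. Fix $\ga''\in(m,\ga)$ with $\ga-\ga''<1$. Put
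$$\beta=\frac1{1-\ga+\si/2},\qquad\beta_0=\frac1{1-\ga},\qquad\ai_1=\frac14\min\Big\{\frac{\beta\si}2,\ (\beta_0-\beta)(\ga-\ga'')\Big\}.$$
Choose $\ga'\in(\ga'',\ga)$ so close to $\ga$ that, with $p_0=\frac{1-\ga''}{1-\ga'}>1$,
\begin{equation}\label{choice}
\ga-\ga'<\frac{\ai_1}4,\qquad\frac1{1-\ga'}>\beta,\qquad p_0-1-\beta(\ga-\ga'')>3\ai_1.
\end{equation}
This is possible because the last expression tends to $(\beta_0-\beta)(\ga-\ga'')$ as $\ga'\to\ga$. The remaining constants are chosen in the order
$$\ai_0,\ p,\ \ai,\ q,\ \kappa,\ \e_0,\ s.$$
The error $\de$ is then taken small depending on all of them, and $\e$ is chosen last.

\subsection{Weighted spaces and lenses}
Let $C_1=\{y\in C:0<r\le1\}$. Let $X_\mu$ be the space of functions on $C_1$ of size $O(r^\mu)$ in the scale invariant $C^{4,1/2}$ sense. Let $Y_\mu$ be the space of functions of size $O(r^{\mu-2})$ in the scale invariant $C^{2,1/2}$ sense. The spaces $X_\mu'$ and $Y'_\mu$ are defined with one derivative less. Separation of variables and Schauder estimates give the following (\cite{CHS}), with or without primes. Here $m\le\mu<\mu'$, and neither number is an exponent.
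\begin{itemize}
\item[(W1)] $L_C:X_\mu\to Y_\mu$ has a bounded right inverse.
\item[(W2)] If $w\in X_\mu$ and $L_Cw\in Y_{\mu'}$, then $w=\sum_{\mu<\ga_j<\mu'}c_jr^{\ga_j}\varphi_j+w_1$ with $w_1\in X_{\mu'}$. The $c_j$ and $w_1$ are bounded linear functions of $(w,L_Cw)$.
\end{itemize}

For a small $\kappa>0$, the \emph{lens} $D(R)\subset\C$ is the intersection of the two open disks centered at $\pm i\kappa R$ whose boundaries pass through $\pm R$. It is convex, it contains $\{|t|<R/2\}$, and it is contained in $\{|t|<R\}$. Its two boundary arcs are graphs over $(-R,R)$ with slope at most $1/\kappa$.

A function \emph{in $X_\mu$ on $D(R)$} is a bounded holomorphic map $D(R)\to X_\mu$ that is real for real $t$. It is measured in the supremum norm. We use the same language for the other spaces. We say that an estimate holds \emph{with loss} if for every $\eta>0$ it holds on $D(R-\eta)$ with a constant $C\eta^{-K}$, where $K$ is independent of $\eta$. Cauchy's estimate bounds $t$-derivatives with loss.

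\subsection{Models}
Fix a smooth cutoff $\chi(r)$ equal to $1$ for $r\le\frac14$ and to $0$ for $r\ge\frac12$.
\begin{defn}
A \emph{model} on $D(R)$ consists of the following data, holomorphic in $t$ and real for real $t$:
\begin{itemize}
\item a curve $c(t)=(\xi(t),t)\in\C^{n+2}$,
\item a linear isometry $O(t)$ from $\C^{n+1}$ onto the orthogonal complement of $c'(t)$, for the complex bilinear form $g_{c(t)}$,
\item a function $v$ in $X_{1+\si}$.
\end{itemize}
It is \emph{$\e_0$-small} if $\xi$, $v$ and the difference between $O$ and the standard inclusion have norm at most $\e_0$, together with their first three $t$-derivatives. Distances between models are measured in the same norm.
\end{defn}
A model determines the coordinates
$$\Psi(z,t)=(z,t)+\chi(r)\big(c(t)+O(t)z-(z,t)\big).$$
Whenever a model is given, we view $M$ in these coordinates. Let $H(f)$ be the mean curvature of the graph of $f$ in the metric $\Psi^*g$, and put $H=H(v)$. The formula for mean curvature is algebraic in the jets of the metric and of $f$, so $H$ makes sense for complex $t$.

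The metric $\Psi^*g$ is smooth in $z$ and equals $dz^2+\varsigma(t)^2dt^2+O(r)$, with $\varsigma$ close to $1$. The cylinder is minimal for $dz^2+\varsigma^2dt^2$ when $\varsigma$ is constant. Since $|v|_2=O(r^{1+\si})$, it follows that $H$ is in $Y_{1+\si}$. It depends smoothly on the data and their first two $t$-derivatives, with bounded derivatives.

Let $P$ be the linearization of $f\mapsto H(f)$ at $v$. For an $\e_0$-small model and $\e\le\e_0$, the same observations give
\begin{equation}\label{P}
P=P_0(t)+P_1(t)\pd_t+P_2(t)\pd_t^2,
\end{equation}
where, in the scale invariant sense,
$$P_0-L_C=O(\e_0r^\si)(\na_y^2,r^{-1}\na_y,r^{-2}),\qquad P_1=O(\e_0)(\na_y,r^{-1}),\qquad P_2=1+O(\e_0).$$
In particular $P-L_C$ maps $X_\mu$ to $Y_{\mu+\si}$ with loss. So does the difference of the operators of two models, with norm proportional to the distance between the models.

\begin{defn}
A model on $D(R)$ \emph{fits $M$ with error $\de$} if
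\begin{itemize}
\item[(F1)] $H$ has norm at most $\de$ in $Y_{1+\si}$ on $D(R)$,
\item[(F2)] $d_v\le\de r^{\ga'}$ at all points of $M$ with $|t|<R$ and $\de^{\ai_0}\le r\le1$,
\item[(F3)] $v=u$ at $r=1$.
\end{itemize}
\end{defn}
Here $\ai_0>0$ is a small constant which is fixed in Section \ref{imp}.

\section{Confining the surface near the axis}
In this section all values of $t$ are real.

\begin{lem}\label{liou}
Let $N$ be a nonzero stationary integral varifold of codimension one in $\R^{n+2}$ with bounded mass ratios, and let $a\in\R$. Suppose that all points of $N$ with large $r$ satisfy $|h-ar^\ga\varphi|\le Cr^{\ga'}$, uniformly in $t$. Then the support of $N$ is $S_a\times\R$.
\end{lem}
\begin{proof}
Let $F(z)$ be the label of the leaf through $z$. Since $\ga'<\ga$, we have $F\to a$ on $N$ as $r\to\infty$, uniformly in $t$. Suppose $b=\sup_NF>a$. Then $r$ is bounded along a maximizing sequence. After translating in $t$, we obtain a limit $N'$ which satisfies the same hypothesis, lies on one side of $S_b\times\R$, and touches it. By (M2), $N'$ contains $S_b\times\R$. This contradicts the hypothesis. The infimum is treated in the same way. So $N\subset S_a\times\R$, and we conclude by the constancy theorem.
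\end{proof}

The next lemma carries closeness from a thin shell all the way to the axis.

\begin{lem}\label{bar}
For every $\Lambda\ge1$ there is $\Lambda'$ such that the following holds for all small $\rho$. Put $\ell=\log(1/\rho)$ and let $\rho^\Lambda\le\lam\le\rho^{1+1/\Lambda}$. Take the coordinates of an $\e_0$-small model on an interval $|t-t_0|<T$. Let $f$ be defined there for $\Lambda\lam<r\le\ell\rho$, with
$$|f|\le\theta r,\qquad|f|_2\le\Lambda(r^{1+\si}+\lam),\qquad|H(f)|\le\Lambda\lam^{1-\ga'}r^{\ga'-2}.$$
Suppose $d_f\le\lam^{1-\ga'}r^{\ga'}$ on $M\cap\{\rho\le r\le\ell\rho\}$. Then
$$d_f\le\Lambda'\lam^{1-\ga'}r^{\ga'}\quad\text{on }M\cap\{r\le\rho,\ |t-t_0|\le T-\ell^2\rho\}.$$
\end{lem}
\begin{proof}
Extend $\varphi$ to a positive continuous function of $z/|z|$ which is independent of $h$ near $C$. For a small constant $\iota>0$ put
$$\omega(t)=1+\Big(\frac\rho\lam\Big)^{1-\ga'}\frac{\cosh(\iota(t-t_0)/\rho)}{\cosh(\iota T/\rho)},\qquad\Upsilon=\lam^{1-\ga'}\omega(t)\,r^{\ga'}\varphi.$$
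For $r\le\rho$ we have $r|\omega'|\le\iota\omega$ and $r^2|\omega''|\le\iota^2\omega$. So by (\ref{super}) we can fix $\iota$ with
\begin{equation}\label{ups}
(L_C+\varsigma^{-2}\pd_t^2)\Upsilon\le-cr^{-2}\Upsilon\qquad\text{for }r\le\rho.
\end{equation}
Since $\omega\le2$ on the smaller interval, it suffices to bound
$$Q=\sup\{d_f/\Upsilon:\ \text{points of }M\text{ with }r\le\rho,\ |t-t_0|<T\}.$$

Suppose $Q\to\infty$ along a sequence of examples with $\rho\to0$. Recall that $d_f\le\theta r$. Hence, for each fixed $A$, the quotient stays bounded where $r\le A\lam$, and also where $t$ is within $A\rho$ of an endpoint. It is bounded at $r=\rho$ by hypothesis. So the supremum is attained at a point $x_*$ with coordinates $r_*<\rho$ and $t_*$. Moreover $r_*/\lam\to\infty$, and the distance from $t_*$ to the endpoints is much larger than $\rho$.

Dilate by $1/r_*$ about $(0,t_*)$. The graphs of $f$ converge to the cylinder away from the axis. A subsequence of the varifolds converges to a nonzero stationary varifold $N$ in $\R^{n+2}$. There are two cases.
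\begin{itemize}
\item If $r_*/\rho\to0$, then $\omega/\omega(t_*)\to1$ locally uniformly after the dilation. Since $d_f\le Q\Upsilon$ and $Q\Upsilon(x_*)\le\theta r_*$, we get $d_0\le Cr^{\ga'}$ on $N$.
\item If $r_*/\rho$ is bounded below, the hypothesis on $\{\rho\le r\le\ell\rho\}$ gives $d_0=0$ on $N$ for large $r$.
\end{itemize}
In both cases Lemma \ref{liou} shows that $N$ is supported on $C\times\R$. Therefore $Q\Upsilon(x_*)=d_f(x_*)=o(r_*)$.

So near $x_*$ the varifold $M$ lies between the graphs of $f\pm Q\Upsilon$ and touches one of them, say the upper one. At $x_*$ we have $|f|_2+|Q\Upsilon|_2=o(r)$ and $|H(f)|\le Cr^{-2}\Upsilon$. By (\ref{ups}),
$$H(f+Q\Upsilon)\le\big(C-cQ+o(Q)\big)r^{-2}\Upsilon<0.$$
This contradicts (M1).
\end{proof}

\section{The linearized equation}
Fix an $\e_0$-small model on $D(R)$, where $R\le R_0$.

\subsection{Expansions at the axis}
\begin{lem}\label{exp}
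The following statements hold with loss.
\begin{enumerate}
\item Let $m\le\mu<\mu'\le1+\si$, where neither number is an exponent. Let $w$ be in $X_\mu$ and $Pw$ in $Y_{\mu'}$. If no exponent lies in $(\mu,\mu')$, then $w$ is in $X_{\mu'}$. Otherwise let $\ga_*$ be the smallest such exponent. Then $w=J+w_1$, where $J(t)$ is a homogeneous Jacobi field of degree $\ga_*$ and $w_1$ is in $X_{\min\{\mu',\ga_*+\si\}}$. The same holds with primes.
\item If $w$ is in $X'_\mu$, vanishes at $r=1$, and $Pw$ is in $Y_\mu$, then $w$ is in $X_\mu$.
\item Let $\mu\in\{\ga+\si,\si,1+\si\}$. There is a linear operator $\J$, local in $t$, with the following property. If $F$ is in $Y'_\mu$ and vanishes for $r\ge\frac12$, then $\J F$ is in $X'_\mu$, vanishes near $r=1$, and $P\J F-F$ is in $Y_{1+\si}$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), write $L_Cw=Pw-(P-L_C)w$ and apply (W2) at each $t$. Each application improves the weight by up to $\si$, so finitely many suffice. Once $\ga_*$ has been crossed we know that $w$ is in $X_{\ga_*}$, and one more application gives the stated weight of $w_1$.

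For (2), note that $P_1\pd_t+P_2\pd_t^2$ has order one in $y$. With loss it therefore maps $X'_\mu$ to $Y_{\mu+1}$. Now apply Schauder estimates to $P_0(t)$.

For (3), by (W1) and a Neumann series, $P_0(t):X'_\mu\to Y'_\mu$ has a right inverse $G(t)$ which is holomorphic in $t$. Let $\tilde\chi(r)$ be a cutoff equal to $1$ on the support of $F$ and vanishing near $r=1$. Then
$$P(\tilde\chi GF)-F=[P_0,\tilde\chi]GF+(P_1\pd_t+P_2\pd_t^2)\tilde\chi GF$$
is in $Y_{\mu+1}$, without a prime. Repeat with this remainder and a larger cutoff until the weight reaches $1+\si$. By the choice of $\si$, none of the weights used is an exponent.
\end{proof}

\subsection{Holomorphic extension}
Let $0<\eta<R/10$, and consider the real slab $\Omega=C_1\times\{|t|<R-\eta/4\}$. Put
$$\no W_E^2=\int_\Omega|\na_yW|^2+|\pd_tW|^2+r^{-2}|W|^2.$$
Let $E_0$ be the closure in this norm of the smooth functions compactly supported in the interior of $\Omega$.

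\begin{lem}\label{lin}
Let $\e_0$ be small depending on $\kappa$. Let $F$ be in $Y_{\ga+\si}$ on $D(R)$. Let $W$ be a real function on $\Omega$ which vanishes at $r=1$ and has $\no W_E<\infty$. Then there is a unique $w$ with $Pw=F$ and $w-W\in E_0$. It extends holomorphically to $D(R-\eta)$, where
$$w=a(t)r^\ga\varphi+w_1,\qquad\sup|a|+\no{w_1}_{X_{\ga+\si}}\le C\eta^{-K}\big(\no F_{Y_{\ga+\si}}+\no W_E\big).$$
\end{lem}
\begin{proof}
By (\ref{P}), the operator $P-L_C-\pd_t^2$ can be written in divergence form with coefficients that are holomorphic in $t$ and of scale invariant size $O(\e_0)$. Since $\ga>m$, we have $rF\in L^2$. So (\ref{hardy}) and the Lax--Milgram theorem give a unique real solution $w$.

Take a cutoff $\zeta(t)$ equal to $1$ near the ends of $\Omega$ and to $0$ for $|t|\le R-\eta/2$. Then $w_0=w-\zeta W$ lies in $E_0$ and solves $Pw_0=F-P(\zeta W)$.

Let $\psi\ge0$ be the function whose graph is the upper arc of $D(R-\eta/2)$, extended by zero. For complex $\vartheta$ with $|\operatorname{Im}\vartheta|<1$ and $|\operatorname{Re}\vartheta|<\kappa\eta/100$, make the substitution
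$$t=\tau+\vartheta\psi(\tau),\qquad\tau\text{ real},$$
in the weak form of the equation for $w_0$. These points lie in $D(R)$. The term $P(\zeta W)$ is unaffected, since it is supported where $\psi=0$. The factor $j=1+\vartheta\psi'$ satisfies $\operatorname{Re}j\ge\frac12$ and $|j|\le2/\kappa$. The new sesquilinear form on $E_0$ has the diagonal
$$\int j^{-1}|\pd_\tau w|^2+j\big(|\na_yw|^2-|A_C|^2|w|^2\big)+O(\e_0/\kappa)\no w_E^2.$$
By (\ref{hardy}) its real part is at least $c\kappa^2\no w_E^2$ if $\e_0$ is small. So the substituted equation has a unique solution $w_\vartheta\in E_0$, which is bounded and holomorphic in $\vartheta$.

For real $\vartheta$ the substitution is a bi-Lipschitz change of variable, so $w_\vartheta(y,\tau)=w_0(y,\tau+\vartheta\psi(\tau))$. Elements of $E_0$ are continuous functions of $\tau$ with values in $L^2(C_1)$. Hence for each $\tau$ with $\psi(\tau)>0$, the map $\vartheta\mapsto w_\vartheta(\cdot,\tau)$ continues $w$ holomorphically to a neighborhood of the vertical segment of $D(R-\eta/2)$ through $\tau$. These continuations agree on overlaps, because they agree on the real axis.

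Integrate the bound on $\no{w_\vartheta}_E$ over $\vartheta\in i(-1,1)$ and use the mean value inequality. This bounds $w(\cdot,t)$ and its $t$-derivatives in $H^1_0(C_1)$, and hence in $rL^2(C_1)$, with loss. The equation $Pw=F$ holds for complex $t$ by analytic continuation. Now apply elliptic regularity for $P_0(t)$ on dyadic annuli finitely many times, keeping the $t$-derivatives on the right hand side. We find that $w$ is in $X_m$. Lemma \ref{exp}(1) finishes the proof.
\end{proof}

\section{Improving a model}\label{imp}
For a small error $\de$ we write
$$L=\log(1/\de),\qquad\eta=L^{-2},\qquad\lam=\de^{1/(1-\ga')}.$$
The notation $A\lesssim B$ means $A\le L^KB$ for some $K$ independent of $\de$. It absorbs constants, and it absorbs all losses incurred by shrinking a lens by a fixed fraction of $\eta$. All radii are at least a fixed number $s>0$.

\begin{prop}\label{step}
There are $\ai_0>0$ and $p\in(1,2)$, depending only on $n$ and the constants of Section \ref{const}, and there are $K,\Lambda$, such that the following holds for $q\in(1,p)$ and small $\de$. To every $\e_0$-small model on $D(R)$ that fits $M$ with error $\de$ we can associate a holomorphic \emph{gap function} $a$ on $D(R-\eta)$, real on the real axis, with these properties.
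\begin{enumerate}
\item $|a|\le L^K\de$.
\item For $|t|<R-\eta$ and $\Lambda\lam\le r\le1$, the varifold $M$ is the graph of $v+W$ with multiplicity one, and
$$|W-a(t)r^\ga\varphi|\le L^K\big(\de r^{\ga+\si}+\de^{p_0}r^{\ga''}\big).$$
\item Suppose that $s\le R'\le R-3\eta$ and
\begin{equation}\label{small}
L^K\sup_{D(R'+\eta)}|a|\le\de^q.
\end{equation}
Then there is a model on $D(R')$, within $L^K\de$ of the given one, that fits $M$ with error $\de^q$. If it is $\e_0$-small, its gap function $\tilde a$ satisfies $|\tilde a-a|\le\de^p$ on the domain of $\tilde a$.
\end{enumerate}
\end{prop}
We prove this in four steps.

\subsection{Step 1 Comparing $M$ with a solution of the linear equation}
We take $\ai_0<\frac1{4(1-\ga')}$ and apply Lemma \ref{bar} with $f=v$ and $\rho=\de^{\ai_0}$. Its hypotheses follow from (F1) and (F2), since $\lam^{1-\ga'}=\de$. Thus $d_v\le\Lambda'\de r^{\ga'}$ on $M$ for all $r\le1$ and $|t|\le R-\eta/16$.

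This bound is a small multiple of $r$ when $r$ exceeds a large multiple of $\lam$. By (M3), starting from $r=1$, there is $\Lambda$ such that $M$ is the graph of $v+W$ for $r\ge\Lambda\lam/2$ and $|t|\le R-\eta/8$. By (F3), $W=0$ at $r=1$. Schauder estimates give
\begin{equation}\label{W}
|W|_2\lesssim\de r^{\ga'},
\end{equation}
with no logarithmic factor where $r\le\eta$. Since $H(v+W)=0$, we get $|H+PW|\lesssim\de^2r^{2\ga'-3}$.

Let $W_c$ be the product of $W$ with a cutoff that vanishes for $r\le\Lambda\lam/2$ and equals $1$ for $r\ge\Lambda\lam$. Then
\begin{equation}\label{src}
|H+PW_c|\lesssim\lam^{1-\ga''}r^{\ga''-2}=\de^{p_0}r^{\ga''-2}.
\end{equation}
Indeed, the quadratic term $\de^2r^{2\ga'-3}$ equals the right hand side times $(\lam/r)^{1-2\ga'+\ga''}$, and this exponent is positive. The cutoff contributes $\lesssim\lam^{-1}$ where $r$ is comparable to $\lam$. For $r\le\Lambda\lam$ the term $|H|\le\de r^{\si-1}$ is also small enough.

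Since $\ga'>m$, we have $\no{W_c}_E\lesssim\de$. Let $w$ be the solution given by Lemma \ref{lin} for $F=-H$ and boundary values $W_c$. Its coefficient $a$ is the gap function, and (1) holds.

By (\ref{super}) and (\ref{P}), $P(r^{\ga''}\varphi)\le-cr^{\ga''-2}$, and $r^{\ga''}\varphi$ has finite energy. The bilinear form of $-P$ is coercive on $E_0$, so the weak maximum principle holds. Together with (\ref{src}) it gives
\begin{equation}\label{Ww}
|W_c-w|\lesssim\de^{p_0}r^{\ga''}.
\end{equation}
This and Lemma \ref{lin} prove (2).

\subsection{Step 2 Separating the gap from the motion of the axis}
Put
$$\Xi=\chi ar^\ga\varphi-\J P(\chi ar^\ga\varphi).$$
The function $P(\chi ar^\ga\varphi)$ is in $Y_{\ga+\si}$. So by Lemma \ref{exp}, $\Xi$ is in $X_\ga$, it differs from $ar^\ga\varphi$ by a function in $X'_{\ga+\si}$, and $P\Xi$ is in $Y_{1+\si}$. All these norms are $\lesssim\de$. Since $\J$ is local in $t$, we also have
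\begin{equation}\label{Xi}
\no\Xi_{X_\ga}+\no{P\Xi}_{Y_{1+\si}}\lesssim\sup_{D(R'+\eta)}|a|\qquad\text{on }D(R'+\eta/2).
\end{equation}

Next we describe how to move the axis and the frame. Let $b(t)\in\C^{n+1}$ and $B(t)\in\mathfrak{so}(n+1,\C)$ be small and holomorphic. Replace $c$ by $c+(b,0)$. Replace $O$ by projecting $O\exp B$ onto the new normal space and orthonormalizing by the Gram--Schmidt process. The new data are holomorphic functions of the old data, of $b$ and $B$, and of first derivatives.

Let $\dot\Psi$ and $\dot H$ be the parts of the resulting changes of $\Psi$ and $H$ that are linear in $(b,B)$, with $v$ fixed. Then $\dot H$ is in $Y_{1+\si}$. The vector field $Z=(D\Psi)^{-1}\dot\Psi$ is smooth in $z$ and vanishes for $r\ge\frac12$. Along the graph of $v$ write $Z=\tau\pd_h+Z^T$, with $Z^T$ tangent to the graph. To first order, changing $\Psi$ is the same as moving the graph by $Z$. Therefore
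\begin{equation}\label{var}
\dot H=P\tau+Z^T\cdot\na H.
\end{equation}
This holds for real $t$, and hence for all $t$. We consider the two variations separately.
\begin{itemize}
\item If $B=0$, the $z$-component of $Z$ on the axis is $T(t)b$, where $T(t)$ is a matrix close to the identity. So $\tau-T(t)b\cdot\nu$ is in $X'_\si$, and $Z^T\cdot\na H$ is in $Y'_\si$.
\item If $b=0$, then $Z=Bz+O(r^2)$. So $\tau-By\cdot\nu$ is in $X'_{1+\si}$, and $Z^T\cdot\na H$ is in $Y'_{1+\si}$.
\end{itemize}
In each case put $\hat\tau=\tau+\J(Z^T\cdot\na H)$, and add the two for general $(b,B)$. The function $\hat\tau$ has the same leading term as $\tau$. If $b$ and $B$ are $\lesssim\de$, then (F1) and (\ref{var}) give
\begin{equation}\label{tau}
|\hat\tau-\tau|\lesssim\de^2,\qquad\no{P\hat\tau-\dot H}_{Y_{1+\si}}\lesssim\de^2.
\end{equation}

Now $w-\Xi$ is in $X'_{\ga+\si}$, and $P(w-\Xi)=-H-P\Xi$ is in $Y_{1+\si}$. By Lemma \ref{exp}(1), $w-\Xi$ is a Jacobi field of degree $0$ plus a function in $X'_\si$. By admissibility we can cancel this field by subtracting $\hat\tau$ for a suitable $b$. The image of the difference under $P$ is still in $Y_{1+\si}$. Applying the lemma again, we find a Jacobi field of degree $1$, which we cancel by a suitable $B$. We obtain
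\begin{equation}\label{dec}
w=\Xi+\hat\tau+\dot v\qquad\text{on }D(R-2\eta),
\end{equation}
with $\dot v$ in $X'_{1+\si}$ and $P\dot v$ in $Y_{1+\si}$. The function $\dot v$ vanishes at $r=1$, so it is in $X_{1+\si}$ by Lemma \ref{exp}(2). The norms of $b$, $B$, $\dot v$ and of any fixed number of their $t$-derivatives are $\lesssim\de$.

\subsection{Step 3 The new model}
Define the new model by changing $(c,O)$ according to $(b,B)$ and replacing $v$ by $v+\dot v$. We mark its quantities with tildes. It satisfies (F3). By Taylor's formula, (\ref{tau}), (\ref{dec}) and $Pw=-H$,
\begin{equation}\label{newH}
\tilde H=H+\dot H+P\dot v+\mathcal E_1=-P\Xi+\mathcal E_2,\qquad\no{\mathcal E_i}_{Y_{1+\si}}\lesssim\de^2.
\end{equation}
By (\ref{Xi}) and (\ref{small}), condition (F1) holds with error $\de^q$ if $K$ is large.

Now let $t$ be real. A point with old coordinates $x$ has new coordinates $x-Z(x)$, up to an error $\lesssim\de^2$. So by (\ref{W}), for $r\ge\de^{2\ai_0}$, the varifold $M$ is the graph of $\tilde v+\tilde W$ in the new coordinates, with
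$$|\tilde W-(W-\tau-\dot v)|\lesssim\de^2r^{-K_1}.$$
Here $K_1$ depends only on $n$. By (\ref{Ww}), (\ref{tau}) and (\ref{dec}),
$$|\tilde W-\Xi|\lesssim\de^{p_0}r^{\ga''}+\de^2r^{-K_1}.$$
If $\ai_0$ is small, there is therefore $p_1>1$, which does not decrease when $\ai_0$ is made smaller, such that
\begin{equation}\label{newW}
|\tilde W-\Xi|\le\de^{p_1}\qquad\text{for }r\ge\de^{2\ai_0}.
\end{equation}
We will take $p<p_1$. Since $r^\ga\le r^{\ga'}$ and $q<2$, the estimates (\ref{Xi}), (\ref{small}) and (\ref{newW}) give (F2) with error $\de^q$.

\subsection{Step 4 The new gap function}
Apply Step 1 to the new model. We obtain $\tilde W_c$, and a solution $\tilde w$ of $\tilde P\tilde w=-\tilde H$ with boundary values $\tilde W_c$, whose coefficient is $\tilde a$. The difference $\tilde w-\Xi$ has the coefficient $\tilde a-a$ and solves
$$\tilde P(\tilde w-\Xi)=-(\tilde H+P\Xi)-(\tilde P-P)\Xi.$$
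By (\ref{newH}) the right hand side is $\lesssim\de^2$ in $Y_{\ga+\si}$.

It remains to estimate the boundary values $\tilde W_c-\Xi$. By (\ref{W}) for the new model, $|\tilde W_c|_2+|\Xi|_2\lesssim\de r^{\ga'}$. So the region $r\le2\de^{2\ai_0}$ contributes $\lesssim\de^{1+2\ai_0(\ga'-m)}$ to $\|\tilde W_c-\Xi\|_E$. On the remaining region we interpolate between this $C^2$ bound and (\ref{newW}). This bounds $\tilde W_c-\Xi$ and its gradient by $\de^{(3+p_1)/4}$, once $\ai_0$ is small enough. We now fix $\ai_0$, and then fix $p>1$ smaller than $2$, $(3+p_1)/4$ and $1+2\ai_0(\ga'-m)$. Lemma \ref{lin} gives $|\tilde a-a|\le\de^p$. This completes the proof of Proposition \ref{step}.\qed

\section{Iterating the improvement}
The following dichotomy is the main consequence of analyticity.

\begin{prop}\label{dich}
For every $\ai>0$ we can choose $\kappa$, $\e_0$ and $s$ with the following property. For every small $\de_0$ there is $\e>0$ such that, if $(M,g)$ is $\e$-close to the cylinder, one of the following holds.
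\begin{itemize}
\item[(A)] Near the origin the singular set of $M$ is a real analytic arc, along which the tangent cones are rotations of $C\times\R$.
\item[(B)] Some $\e_0$-small model fits $M$ with an error $\de\le\de_0$, its gap function is defined on $\{|t|<40s\}$, and
$$\sup_{|t|<40s}|a|\le\de^{1-\ai},\qquad\sup_{|t|\le s/100}|a|\ge\de^{1+\ai}.$$
\end{itemize}
\end{prop}
\begin{proof}
Choose $q>1$ with $q^3<\min\{p,1+\ai\}$, and put $q_1=\frac{1+q}2>\sqrt q$. With $C_0$ from Lemma \ref{three}, choose $\kappa$ so that
\begin{equation}\label{kap}
\frac1{1+q_1}-C_0\kappa>\frac1{1+q},\qquad\frac12-C_0\kappa>\frac13.
\end{equation}
Then choose $\e_0$ as required in the previous sections. Let $s=\exp(-X)$, where $X$ is a large number fixed below.

We start from the model on $D(R_0)$ with $\xi=0$, with $O$ obtained by projecting and orthonormalizing the inclusion, and with $v$ equal to $u$ times a cutoff which vanishes for $r\le\frac34$ and is $1$ near $r=1$. If $\e$ is small, this model is $\e_0/2$-small and fits $M$ with error $\de_0$.

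Put $\de_j=\de_0^{q^j}$, $L_j=\log(1/\de_j)$ and $\eta_j=L_j^{-2}$. Suppose we have a model on $D(R_j)$ that fits with error $\de_j$, with gap function $a_j$. Let $R_{j+1}$ be the largest $R'\in[s,R_j-3\eta_j]$ for which (\ref{small}) holds, and take the next model from Proposition \ref{step}. If there is no such $R'$, we stop. The sum $\sum_jL_j^K\de_j$ is small, so all the models are $\e_0$-small.

Suppose the process never stops. Then the models converge on $D(s)$ to a limit $(c,O,v)$. By (F2) and (M3), away from the curve $c$ the varifold $M$ is the graph of $v$ with multiplicity one, for $|t|<s$. The curve $c$ is real analytic. Since $v=O(r^{1+\si})$, the tangent cone at each of its points is a rotation of $C\times\R$. This is (A).

Suppose the process stops at the index $k$. Put
$$x_j=-\log R_j,\qquad y_j=x_{j+1}-x_j,\qquad\ell_j(x)=-\log\sup_{D(\exp(-x))}|a_j|.$$
All values of $x$ below lie in a bounded range, and the errors $o(L_j)$ and $O(\eta_j)$ are uniform as $\de_0\to0$. By Proposition \ref{step}(1),
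\begin{equation}\label{low}
\ell_j\ge L_j-o(L_j)\quad\text{at a point }x_j+O(\eta_j).
\end{equation}
If $y_j\ge1/L_j$, then $R_{j+1}<R_j-3\eta_j$, so equality holds in (\ref{small}) by maximality. Hence
\begin{equation}\label{up}
\ell_j\le qL_j+o(L_j)\quad\text{at a point }x_{j+1}+O(\eta_j).
\end{equation}

We claim that
\begin{equation}\label{grow}
y_j\ge1/L_j\ \text{ and }\ j+1<k\quad\Longrightarrow\quad y_{j+1}\ge\sqrt q\,y_j.
\end{equation}
Note that $\eta_j=o(y_j)$. Apply Lemma \ref{three} to (\ref{low}), (\ref{up}) and the point $x=x_j+(1+q_1)y_j$. By (\ref{kap}) there is a fixed $c>0$ with
$$\ell_j(x)\le L_j+(1+q-c)(q-1)L_j=\big(q^2-c(q-1)\big)L_j.$$
Since $|a_{j+1}-a_j|\le\de_j^p$ and $p>q^2$, the same bound holds for $\ell_{j+1}(x)$, up to adding $1$. So (\ref{small}) fails for $a_{j+1}$ at all radii $R'\ge\exp(-x)$. Thus $x_{j+2}\ge x$, which proves (\ref{grow}).

The steps before the first one with $y_j\ge1/L_j$ have total length at most $\sum1/L_j<1$. The later steps grow geometrically by (\ref{grow}). Put $Y=\log100$. We can therefore fix $X$, depending on $q$ and $R_0$, so that $x_k>X-Y$ forces $k\ge1$ and $y_{k-1}\ge2Y$. There are now two cases.
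\begin{itemize}
\item If $x_k\le X-Y$, put $i=k$ and $x'=X$. Since (\ref{small}) fails for $R'=s$, we have $\ell_i\le qL_i+o(L_i)$ at a point $x'+O(\eta_i)$.
\item If $x_k>X-Y$, put $i=k-1$ and $x'=x_k$. The same bound holds by (\ref{up}).
\end{itemize}
In both cases $x_i\le X-Y$ and $X+Y-x_i\le2(x'-x_i)$. Lemma \ref{three}, (\ref{low}) and (\ref{kap}) give
$$\ell_i(X+Y)\le L_i+3(q-1)L_i\le q^3L_i\le(1+\ai)L_i.$$
Since $R_i\ge100s$, the $i$-th model satisfies (B).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pf}
Let $\varpi_0\in(0,1)$ be a lower bound for the harmonic measure of the diameter in the half disk $\{|t|<15,\ \operatorname{Im}t>0\}$, at points with $|t|\le4$. We apply Proposition \ref{dich} with $\ai=\varpi_0\ai_1/10$.

Suppose we are in case (B), and put $\rho=\de^\beta$. By Proposition \ref{step}(2) and (\ref{choice}),
\begin{equation}\label{meso}
|W-a(t)r^\ga\varphi|\le\de^{1+2\ai_1}r^\ga\qquad\text{for }\rho/10\le r\le L\rho,\quad|t|<40s.
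\end{equation}
Proposition \ref{step}(2) shows that this remains true if $\de$ is replaced throughout by any larger small number.

\subsection{The surface is smooth where the gap function is not too small}
\begin{lem}\label{smooth}
In case (B), let $\de$ be small, $|t_0|\le s$ and $|a(t_0)|\ge\de^{1+2\ai}$. Then $M$ has no singular point with $t=t_0$ and $r\le1$, in the coordinates of the model.
\end{lem}
\begin{proof}
Put $a_0=a(t_0)$, $\lam_0=|a_0|^{1/(1-\ga)}$ and $f=v+a_0r^\ga\varphi$. We check the hypotheses of Lemma \ref{bar} for $f$, $\lam_0$, $\rho$ and $T=L^3\rho$. The number $\lam_0$ lies between $\de$ and $\de^{(1-\ai)\beta_0}$, and $(1-\ai)\beta_0>\beta$. For $r\le1$, (\ref{choice}) gives
\begin{equation}\label{room}
\lam_0^{1-\ga'}r^{\ga'}=|a_0|r^\ga(\lam_0/r)^{\ga-\ga'}\ge\de^{\ai_1/4}|a_0|r^\ga\ge\de^{1+\ai_1}r^\ga.
\end{equation}
Cauchy's estimate gives $|a(t)-a_0|\le\de^{1+2\ai_1}$ for $|t-t_0|<T$. So (\ref{meso}) and (\ref{room}) give the required bound on $d_f$ in the shell. By (F1) and (\ref{P}),
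$$|H(f)|\le\de r^{\si-1}+C|a_0|r^{\ga-2}\big(r^\si+(\lam_0/r)^{1-\ga}\big)$$
when $r/\lam_0$ is large. For $r\le L\rho$ we have $r^\si\le\de^{3\ai_1}$. By (\ref{room}), it follows that $|H(f)|\le C\lam_0^{1-\ga'}r^{\ga'-2}$.

Lemma \ref{bar} now gives $d_f\le C\lam_0^{1-\ga'}r^{\ga'}$ for $r\le\rho$ and $|t-t_0|\le\rho$. By (M3), $M$ is a smooth graph of multiplicity one there when $r\ge C\lam_0$. Suppose the lemma fails along a sequence with $\de\to0$, and dilate by $1/\lam_0$ about $(0,t_0)$. By Lemma \ref{liou}, a subsequence converges to $S_{\pm1}\times\R$, with multiplicity one. This limit is smooth, so Allard's theorem excludes singular points with $r\le C\lam_0$ as well.
\end{proof}

\subsection{Gap functions at consecutive scales agree}
\begin{lem}\label{agree}
Suppose that (B) holds for $M$ and for the dilate $2M$, with gap functions $a_1$ and $a_2$. Let $\de$ be the larger of the two errors, and assume it is small. Then
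$$|a_2(2t)-2^{1-\ga}a_1(t)|\le\de^{1+\ai_1}\qquad\text{for real }|t|\le15s.$$
\end{lem}
\begin{proof}
Dilate the second model by $\frac12$. Its gap function becomes $2^{\ga-1}a_2(2t)$, which we denote by $a_2$ for the rest of the proof. Fix $t_0$ and work in balls of radius comparable to $\rho=\de^\beta$. For $j=1,2$, let
$$N_j=c_j(t_0)+O_j(t_0)C+\R c_j'(t_0)$$
be the tangent cylinder of the $j$-th model. Near $c_j(t_0)$ the graph of $v_j$ lies within $C\rho^{1+\si}$ of $N_j$.

At scale $\rho$, the varifold $M$ is close to $N_j$ near $c_j(t_0)$. Both curves $c_j$ must then pass through the region where $M$ is not nearly flat at this scale, so $|c_1(t_0)-c_2(t_0)|=o(\rho)$. Freezing the metric at $c_1(t_0)$ costs errors $O(\rho^2)$. Up to such errors, $N_1$ and $N_2$ are congruent.

Note that $\rho^{1+\si}=\de^{1+\beta\si/2}\rho^\ga$. By (\ref{meso}), on the region where the distance to the axis is comparable to $\rho$, the height of $M$ over $N_j$ is
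$$a_j(t_0)r^\ga\varphi+O(\de^{1+2\ai_1}\rho^\ga).$$
These heights are $O(\e_1\rho)$, where $\e_1=\de^{-\ai}\rho^{\si/2}$. So $N_2$ is within $C\e_1\rho$ of $N_1$ on this region. The cylinders congruent to $N_1$ form a finite dimensional manifold. Its tangent space consists of the normal components of Killing fields, and these are determined by their restrictions to the region. Hence the height of $N_2$ over $N_1$ is such a normal component plus $O(\e_1^2\rho)$. Heights over $N_1$ and $N_2$ add up to an error of the same order.

On each link, the normal components of Killing fields are combinations of eigenfunctions with exponents $0$ and $1$. They are therefore orthogonal to $\varphi$. Projecting onto $\varphi$ gives
$$|a_1(t_0)-a_2(t_0)|\le C\de^{1+2\ai_1}+C\de^{1-2\ai+\beta\si/2}.$$
Since $\beta\si/2\ge4\ai_1$, the lemma follows.
\end{proof}

\subsection{Conclusion}
Choose analytic coordinates centered at $o$ in which $g$ is Euclidean at $o$ and the tangent cone is $C\times\R$. The dilates $M_i=2^iM$, with the rescaled metrics, are $\e_i$-close to the cylinder with $\e_i\to0$. If (A) holds for some $M_i$, we are done. Otherwise (B) holds for all large $i$, with errors $\de_i\to0$ and gap functions $a_i$. We show that $o$ is then an isolated singular point.

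Put $f_i(t)=a_i(st)$ and $\de=\max\{\de_i,\de_{i+1}\}$. The function $f_{i+1}(2t)-2^{1-\ga}f_i(t)$ is $O(\de^{1-\ai})$ on the disk $|t|<15$. By Lemma \ref{agree} it is at most $\de^{1+\ai_1}$ on the real diameter. The two constants theorem in the two half disks gives
$$|f_{i+1}(2t)-2^{1-\ga}f_i(t)|\le C\de^{1+\varpi_0\ai_1-\ai}=C\de^{1+9\ai}\qquad\text{for }|t|\le4.$$
One of the two terms on the left has size at least $\de^{1+\ai}$ somewhere in $|t|\le\frac1{100}$. So both have size at least $\frac12\de^{1+\ai}$ there. Writing $\no\cdot_\varrho$ for the $L^2$ mean over the circle of radius $\varrho$, we obtain
$$\sup_{|t|\le4}|f_{i+1}(2t)-2^{1-\ga}f_i(t)|=o(1)\no{f_i}_{1/2}.$$
By Lemma \ref{mono} there is an integer $N\ge0$ such that $|f_i(t)|/\no{f_i}_1\to|t|^N$ uniformly on $|t|\le\frac12$. Since $\no{f_i}_1\ge c\de_i^{1+\ai}$, for large $i$ we have
$$|a_i(t)|\ge\de_i^{1+2\ai}\qquad\text{for real }s/8\le|t|\le s/2.$$
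By Lemma \ref{smooth}, $M_i$ has no singular points at these values of $t$.

Suppose singular points $(z,t)\ne o$ of $M$ approach $o$. By Allard's theorem, $|z|=o(|t|)$ along them. Choose $i$ with $s/5\le2^i|t|\le2s/5$. By Proposition \ref{step}(2), the corresponding singular point of $M_i$ lies within $o(1)$ of the curve of the model. So its $t$-coordinate in that model has absolute value in $[s/8,s/2]$. This is a contradiction, and Theorem \ref{main} is proved.\qed

\subsection{Proof of Corollary \ref{euc}}
Minimizing quadratic cones are admissible by Appendix \ref{quad}. If an area-minimizing hypersurface in Euclidean space has a tangent cone $C\times\R$ with $C$ quadratic, then this tangent cone is unique. This is due to Simon (\cite{S2}) when $n\ge8$, to Sz\'ekelyhidi (\cite{Sz1}) for the cone over $S^3\times S^3$, and to Firester, Tsiamis and Wang (\cite{FTW}) for the cone over $S^2\times S^4$. So (1) follows from Theorem \ref{main}.

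In ambient dimension $9$, all but countably many singular points have a tangent cone of the form $C\times\R$, by Almgren's stratification (see \cite{S1}). So (2) follows from (1).\qed

\appendix
\section{Two lemmas on holomorphic functions}
The first lemma is the three circles theorem for lenses.
\begin{lem}\label{three}
There is an absolute constant $C_0$ such that the following holds for small $\kappa$. Let $x_0<x_1<x_2$, let $a$ be holomorphic on $D(\exp(-x_0))$, and put $\ell(x)=-\log\sup_{D(\exp(-x))}|a|$. Suppose that $\ell(x_0)\ge A$ and $\ell(x_1)\le B$, and that
$$\varpi=\frac{x_1-x_0}{x_2-x_0}-C_0\kappa>0.$$
Then $\ell(x_2)\le A+(B-A)/\varpi$.
\end{lem}
\begin{proof}
In the conformal coordinates $\varrho=-\log|t|$ and $\phi=\arg t$, the boundary of $D(\exp(-x))$ is the curve $\varrho=x+k(\phi)$, where $k(\phi)=\operatorname{arcsinh}(\kappa|\sin\phi|)$ is $\kappa$-Lipschitz. Consider the strip between the curves $x_0$ and $x_2$, with $\phi\in\R$. Let $\omega$ be its harmonic measure at a point of the curve $x_1$ with angle $\phi_1$, and let $\varpi'$ be the $\omega$-measure of the curve $x_2$. Since $\varrho$ is bounded and harmonic,
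$$x_1+k(\phi_1)=x_0+\varpi'(x_2-x_0)+\int k\,d\omega.$$
Harmonic measure decays exponentially along a Lipschitz strip, at the scale of its width. So $\int|\phi-\phi_1|\,d\omega\le C_0(x_2-x_0)$, and hence $\varpi'\ge\varpi$. As $\log|a|$ is subharmonic and $\ell(x_2)\ge A$, we get $\ell(x_1)\ge A+\varpi(\ell(x_2)-A)$.
\end{proof}

\begin{lem}\label{mono}
Let $f_i$ be nonzero holomorphic functions on $\{|t|<10\}$, and let $c_*>0$. Suppose that
$$\sup_{|t|\le4}|f_{i+1}(2t)-c_*f_i(t)|=o(1)\no{f_i}_{1/2}.$$
Then there is an integer $N\ge0$ such that $|f_i(t)|/\no{f_i}_1\to|t|^N$ uniformly on $|t|\le\frac12$.
\end{lem}
\begin{proof}
Put $n_i=\log_2(\no{f_i}_2/\no{f_i}_1)\ge0$ and $n_i'=\log_2(\no{f_i}_1/\no{f_i}_{1/2})$. The hypothesis gives $n_{i+1}=n_i'+o(1)$. Let $\pi_k$ be the squared modulus of the $k$-th Taylor coefficient of $f_i/\no{f_i}_1$. Then $\sum\pi_k=1$, $4^{n_i}=\sum\pi_k4^k$ and $4^{-n_i'}=\sum\pi_k4^{-k}$. Hence
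$$4^{n_i-n_i'}=\sum_{k,l}\pi_k\pi_l\cosh\big((k-l)\log4\big)\ge1.$$
If $n_i-n_i'\le\e$ with $\e$ small, this identity shows that some integer $N$ satisfies
\begin{equation}\label{conc}
\sum_{k\ne N}\pi_k4^{|k-N|}\le C\e,\qquad\text{and so}\qquad|n_i-N|\le C\e.
\end{equation}
Thus $n_{i+1}\le n_i+o(1)$ always, and $n_i$ drops by a definite amount whenever it is a definite distance from the integers. For large $i$ the sequence therefore cannot cross any given non-integer value upward, and it cannot accumulate at one. So it converges to an integer $N$. Then $n_i-n_i'\to0$, and (\ref{conc}) gives $\pi_N\to1$. The conclusion follows from Cauchy's formula.
\end{proof}

\section{Quadratic cones are admissible}\label{quad}
Let $k+l=n-1$, and let $C$ be the cone over $S^k\big(\sqrt{k/(n-1)}\big)\times S^l\big(\sqrt{l/(n-1)}\big)$. Assume that $C$ is area-minimizing, so that $n\ge7$. Then $C$ is strictly minimizing (\cite{HS}\cite{Lin}).

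On the link, $|A|^2=n-1$. The eigenfunctions are products of spherical harmonics of degrees $(i,j)$, with eigenvalues
$$(n-1)\Big(\frac{i(i+k-1)}k+\frac{j(j+l-1)}l-1\Big).$$
For $(0,0)$ this is $-(n-1)>-(n-2)^2/4$, so $C$ is strictly stable. For $(1,0)$ and $(0,1)$ it is $0$. These have exponent $0$ and come from translations. For $(1,1)$ it is $n-1$. These have exponent $1$ and come from rotations that mix the two factors. All other eigenvalues exceed $n-1$, so their exponents exceed $1$.

\end{document}
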